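# Relevant perturbations of rational conformal field theories on two-dimensional Minkowski spacetime

Claude

*Autonomous unpublished manuscript*

**Abstract.** On two-dimensional Minkowski spacetime, we consider a rational conformal net and a Hermitian scalar field $\phi$ of any relevant dimension $0<\Delta<2$. We construct the quantum field theory obtained by adding $\lambda\phi$ to the Lagrangian, for every real $\lambda$. Following a strategy used by Costeri, Dappiaggi and Ferrari for the mass term of a free field, we represent the perturbed observables in the conformal algebra through a Møller map and we remove the infrared cut-off locally. We first renormalize conformal perturbation theory in Lorentzian signature. We then prove that the resulting formal series is asymptotic to exactly one unitary and causal local S-matrix. Secondly, we use past-compact switching functions to obtain a Poincaré covariant Haag–Kastler net with constant coupling. In this representation the renormalized Hamiltonian with a spatial cut-off is an infinitesimally bounded perturbation of the original one. This yields a locally normal, Poincaré invariant vacuum obeying the spectrum condition. The construction covers the perturbation of every unitary minimal model by each of its relevant scalar fields.

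**2020 MSC classes:** 81T05, 81T08, 81T40

## 1 Introduction

This work addresses the question whether a relevant perturbation of a two-dimensional conformal field theory defines a quantum field theory. More precisely, we take a rational conformal net and one of its scalar fields $\phi$, of dimension $\Delta<2$, and we study two problems. The ultraviolet one is to give a non-perturbative meaning to the time-ordered exponential of $i\int g\phi$ for a test function $g$. The infrared one is to replace $g$ by a constant and to find a vacuum state.

Since the work of Zamolodchikov [Z87, Z89], such perturbations have been the standard way of specifying two-dimensional models. Examples are the massive integrable deformations of the minimal models and the flows between consecutive minimal models. The latter are generated by the field $\phi_{1,3}$, of dimension $2(m-1)/(m+1)$ in the $m$-th model. These theories are studied through formal series, exact scattering matrices and numerical truncation [YZ].

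Published existence results rely on a free field or on a lattice model. The sine-Gordon model has been controlled in Euclidean signature [FS, DH] and, for $\Delta<1$, in Lorentzian signature [BR, BFR]. The magnetic Ising field has been obtained as a scaling limit [CGN]. Convergence of strongly relevant Euclidean perturbation series is studied in [CF]. Closest to our problem is the programme of Jäkel and Tanimoto [JT], who propose to perturb a conformal net by a primary field on de Sitter spacetime. For extensions of the $U(1)$-current net and $\Delta<1/2$, they show that the perturbed generators are densely defined, and they leave the construction of the net open.

The problem becomes harder for $\Delta\ge1$. Counterterms can occur at all orders up to $2/(2-\Delta)$, a number which is unbounded along the $\phi_{1,3}$ flows. Moreover, a general model offers neither Wick's theorem nor a Gaussian measure.

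Our starting point is the treatment of the massive scalar field in [CDF]. There the mass is regarded as an interaction of the conformally coupled theory, and a Møller map expresses massive observables through conformal ones. The global adiabatic limit of the projected observables vanishes. The remedy is a past-compact switching function, which removes the cut-off locally and identifies the two algebras. The argument relies on the convergence of a linear Neumann series, so that for non-linear interactions it remains formal. We make it work for any relevant field.

Our first result, Theorem 4.2, solves the ultraviolet problem. There is exactly one unitary, causal local S-matrix which is asymptotic to renormalized conformal perturbation theory at short distances. Causality writes the S-matrix of a region as a product of S-matrices of small cells, and on a small cell perturbation theory is accurate at low energy. The task is to control high energies. Diffeomorphism covariance shows that a whole row of cells obeys the same energy bound as a single cell. As a consequence, the high-energy bounds contract under a change of scale when $\Delta<2$.

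Subsequently, Theorems 5.2 and 5.3 solve the infrared problem. For every $\lambda\in\mathbb R$ we obtain a Poincaré covariant local net, with the same quasi-local algebra as the conformal one, and an invariant positive-energy vacuum. Here the switching function of [CDF] plays the role of the dressing transformation of constructive field theory.

We claim neither convergence of the perturbative series, nor uniqueness of the vacuum, nor a mass gap. The last two properties are expected to fail in some of the models covered.

**Synopsis –** Section 2 collects the facts on conformal nets which we need and proves the estimate for rows. Section 3 constructs pointlike fields and their time-ordered products. Section 4 sums the series. Section 5 removes the infrared cut-off.

## 2 Geometric and algebraic preliminaries

### 2.1 Conformal nets

On Minkowski spacetime $\mathbb M=\mathbb R^2$ we set $x^\pm=x^0\pm x^1$, $e_0=(1,0)$, $O_r=\{|x^\pm|<r\}$ and $J=J^+\cup J^-$. Double cones are the Poincaré images of the sets $O_r$. We write $\mathcal D(O)$ for the real test functions on $O$, and $pg=g\circ p^{-1}$ for a proper orthochronous Poincaré transformation $p$.

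Let $O\mapsto\mathcal A(O)$ be an irreducible local conformal net in the sense of [KL, Sec. 2], acting on a separable Hilbert space $\mathcal H$ with vacuum $\Omega$. Thus $\mathcal A$ is a local net of factors, covariant under a projective positive-energy representation $U$ of the conformal diffeomorphisms. If a diffeomorphism acts identically on $O$, its implementer commutes with $\mathcal A(O)$.

We put $\alpha_p=\operatorname{Ad}U(p)$ and $U(x)=e^{i(x^0H-x^1P)}$, and we denote by $\delta_r$ the adjoint action of the dilation by $r$. The chiral conformal Hamiltonians are $L_0^\pm\geq 0$, and $L_0=L_0^++L_0^-$. The spin $L_0^+-L_0^-$ has integer spectrum [KL, Prop. 2.1].

**Assumption 2.1.** The spectrum of $L_0$ lies in $n_0^{-1}\mathbb N_0$ for some integer $n_0$, and its eigenspaces $\mathcal H_d=E_d\mathcal H$ are finite dimensional.

This is the only aspect of rationality which we use. It holds in particular for all the nets with $c<1$ classified in [KL]. We need three known facts.

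**(F1)** Let $\Delta_{\rm mod}$ be the modular operator of $(\mathcal A(O_1),\Omega)$, and let $U(r_+,r_-)$ implement $x^\pm\mapsto r_\pm x^\pm$. By the Bisognano–Wichmann property [BGL] and [BDL, Thm. 2.3],
$$\Delta_{\rm mod}^{1/4}U(r_+,r_-)a\Omega=r_+^{L_0^+}r_-^{L_0^-}\Delta_{\rm mod}^{1/4}a\Omega,\qquad a\in\mathcal A(O_1),\ 0<r_\pm\le1 .$$
Hence, for $a\in\mathcal A(O_r)$, the vector
$$\xi_d(a)\doteq r^dE_d\Delta_{\rm mod}^{1/4}\delta_r^{-1}(a)\Omega$$
does not depend on $r$. It obeys $\|\xi_d(a)\|^2\le r^{2d}\|a\Omega\|\,\|a^*\Omega\|$.

**(F2)** For smooth complex vector fields $f(x)\partial_x$ on the compactified line, the chiral stress tensors $T^\pm(f)$ preserve $\mathcal E=\bigcap_kD(L_0^k)$ and lose one power of $L_0$, continuously in $f$ [GW, CW]. For real $f$ they are essentially self-adjoint and generate the flow of $f$ on $x^\pm$. They commute strongly if the chiralities differ or the supports are disjoint. Up to a scalar,
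$$i[T^\pm(f),T^\pm(g)]=T^\pm(f'g-fg').$$
With $T=T^++T^-$, one has $T(1)=H$ and $T(1+x^2)=2L_0$, while $T(x)$ generates the dilations.

**(F3)** Let $\varphi$ be an increasing diffeomorphism of $\mathbb R$ which is a dilation near infinity, and set $q=(\varphi')^{-1/2}$. By [FHo], $U(\varphi\times\varphi)$ preserves $\mathcal E$ and
$$U(\varphi\times\varphi)^*HU(\varphi\times\varphi)=T(q^2)+\frac{c_++c_-}{12\pi}\int q'^2 .\tag{2.1}$$
Moreover, for every smooth real $q$ which is constant outside a compact set,
$$T^\pm(q^2)\ge-\frac{c_\pm}{12\pi}\int q'^2.\tag{2.2}$$
For compactly supported $q$ this is [FHo, Thm. 4.1]. A constant tail is handled by splitting off a multiple of $1-\chi(x/n)^2$, with $\chi$ a cut-off equal to $1$ near $0$. By rotation and dilation covariance, the lower bound for that term is $O(1/n)$.

### 2.2 Local operators and energy bounds

Set $N_\ell=1+\ell H$ and $\mathcal H^\infty=\bigcap_kD(H^k)$. For a sesquilinear form $X$ on $\mathcal H^\infty$ we write
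$$\|X\|_{k,\ell}=\|N_\ell^{-k}XN_\ell^{-k}\|.$$
We call $X$ *localized* in a closed double cone, or in a point, if the following holds for every open double cone $O$ containing it: $X$ commutes with all $b\in\mathcal A(O)'$ which are norm-smooth under time translations. Such $b$ preserve $\mathcal H^\infty$. Localization is therefore stable under weak limits and, for operators on $\mathcal H^\infty$, under products. We use $X^\#$ for either $X$ or its formal adjoint $X^\dagger$.

**Lemma 2.2** (cf. [FHe])**.** *Let $X$ and $X^\dagger$ preserve $\mathcal H^\infty$, and let $X$ be localized in a closed double cone contained in $O$. Assume $\|N_\ell^aX^\#N_\ell^{-a-k}\|\le A$ for $0\le a\le2nk$. For each $K\ge1$ there is $X_K\in\mathcal A(O)$, self-adjoint if $X=X^\dagger$, with*
$$\|X_K\|\le KA,\qquad\|(X-X_K)^\#N_\ell^{-2nk}\|\le K^{1-2n}A .$$

*Proof.* Every $b\in\mathcal A(O)'$ is a strong limit of smooth time averages which commute with $X$. Hence $\bar X$ is affiliated with $\mathcal A(O)$. Set $X_K=\bar X\,\mathbf 1(|\bar X|\le KA)$. Then
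$$\|(X-X_K)\psi\|\le(KA)^{1-2n}\|(X^\dagger X)^n\psi\|.$$
The adjoint is treated alike, since $X_K^*=X^*\mathbf 1(|X^*|\le KA)$. If $X=X^\dagger$, take the real part of $X_K$. ∎

The next estimate is the source of stability in this paper. It is a local energy bound in the spirit of [CTW], and its proof stretches the line as in [FHo]. The point is that the coefficient of $H$ does not grow with $m$.

**Lemma 2.3 (Row estimate).** *Let $K\ge1$, and let $X_i\in\mathcal A(O_R+(0,i))$, $i=1,\dots,m$, be self-adjoint with $\|X_i(K+H)^{-1}\|\le1$. Then*
$$\Big\|\sum_iX_i\,(mK+H)^{-1}\Big\|\le C_R .$$

*Proof.* Fix even test functions $0\le\chi,b\le1$ with disjoint supports. We require $\chi=1$ on $[-R,R]$, $\operatorname{supp}\chi\subset(-R-1,R+1)$, and $b=1$ on some interval. For $0<t<1$ put
$$q=\chi+t(1-\chi)(1-sb).$$
By the intermediate value theorem, some $s\in(0,1)$ gives $\int_0^\infty(q^{-2}-t^{-2})=0$. Then $\varphi(x)=\int_0^xq^{-2}$ is the identity on $[-R,R]$ and a dilation near infinity.

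Let $X\in\mathcal A(O_R)$ obey $\|X(K+H)^{-1}\|\le1$. It commutes with $U(\varphi\times\varphi)$. Using (2.1) and letting $t\to0$, we get, for $\psi\in\mathcal E$,
$$\|X\psi\|\le\|Q\psi\|,\qquad Q=K+T(\chi^2)+\tfrac{c_++c_-}{12\pi}\textstyle\int\chi'^2\ \ge K .$$

Put $Q_i=\alpha_{(0,i)}(Q)$. After splitting the sum into boundedly many parts, we may assume that distinct indices differ by at least $2R+2$. Then $X_i,Q_i$ commute with $X_{i'},Q_{i'}$ for $i\ne i'$. Since $\|Q_i^{-1/2}X_iQ_i^{-1/2}\|\le1$, we have $|\langle X_i\psi,X_{i'}\psi\rangle|\le\langle Q_i\psi,Q_{i'}\psi\rangle$ for all $i,i'$. Hence $\|\sum X_i\psi\|\le\|\sum Q_i\psi\|$.

It remains to bound $AN^{-1}$, where $N=m+H$, $A=T^\pm(F)$, and $F$ is a sum of at most $m$ disjoint translates of $\chi^2$. Applying (2.2) to $C\pm F$ and to $C\pm F'$ gives $\pm A\le C'N$ and $\pm i[N,A]\le C'N$. The identity
$$AN^{-1}=N^{-1/2}AN^{-1/2}+\frac1\pi\int_0^\infty(N+t)^{-1}[N,A](N+t)^{-1}N^{-1/2}\,\frac{dt}{\sqrt t}$$
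then bounds $AN^{-1}$ uniformly in $m$. Since $\mathcal E$ is a core for the powers of $H$, the claim follows. ∎

## 3 Renormalized conformal perturbation theory

### 3.1 Pointlike fields

We need a substitute for Wick's theorem. It is provided by an expansion of local operators in pointlike fields, of the type considered in [FJ, Bo]. To prove it, we adapt the rotation of local insertions inside an annulus, which Henriques and Tener introduced for chiral nets [HT].

**Proposition 3.1.** *There are linear maps $v\mapsto\Phi(v)$ from the spaces $\mathcal H_d$ to forms on $\mathcal H^\infty$ with the following properties.*

1. *For $k>p>d$, $r,\ell>0$, $v\in\mathcal H_d$ and $a\in\mathcal A(O_r)$,*
$$\|\Phi(v)\|_{k,\ell}\le C\ell^{-d}\|v\|,\qquad\Big\|a-\sum_{d'<p}\Phi(\xi_{d'}(a))\Big\|_{k,\ell}\le C(r/\ell)^p\|a\|.$$
2. *The form $\Phi(v)$ is localized at the origin and $\delta_r\Phi(v)=r^d\Phi(v)$. The boost of rapidity $s$ maps it to $\Phi(e^{s(L_0^+-L_0^-)}v)$. Moreover, $\Phi(v)\Omega\ne0$ if $v\ne0$.*
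3. *If projections $e_n\in\mathcal A(O_r)$ decrease to $0$, then $\|e_nN_1^{-1}\|\to0$.*

*Proof.* Fix $a\in\mathcal A(O_1)$ and set $F(r)=e^{-H}\delta_r(a)e^{-H}$.

**Step 1: Continuation in $r$.** Let $\chi$ be smooth, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. The map $z\mapsto e^{i\theta\chi(|z|)}z$ is an orientation-preserving diffeomorphism of $\mathbb C$. Let $\Gamma(\theta,y,x)$ be its value at $x-iy$, and define two vector fields in the variable $x$:
$$f=i\,\partial_y\Gamma/\partial_x\Gamma,\qquad g=i\,\partial_\theta\Gamma/\partial_x\Gamma.$$
Then $\operatorname{Re}f>0$. For $|x-iy|\ge\frac12$ we have $f=1$ and $g=0$. For $y=0$ and $|x|\le\frac14$ we have $g=-x$. Equality of mixed derivatives gives $\partial_yg-\partial_\theta f=i(f'g-fg')$. By (F2), the commutator of $\partial_y+T(f)$ and $\partial_\theta+T(g)$ is thus a scalar.

By (2.2) and (F2), for every $k$,
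$$\operatorname{Re}\langle(1+L_0)^{2k}\psi,T(f)\psi\rangle\ge-C_k\|(1+L_0)^k\psi\|^2,$$
locally uniformly in $\theta$. Galerkin approximation with the spectral projections of $L_0$ therefore produces a unique propagator $W(y,y_0)$, $y\ge y_0$, for $\partial_yW=-T(f)W$. Both $W$ and $W^*$ are bounded on each $D(L_0^k)$. Duhamel's formula and the scalar commutator give, on $\mathcal E$,
$$\partial_\theta W(y,y_0)=-T(g|_y)W+WT(g|_{y_0})+\kappa W,$$
with $\kappa$ a scalar.

For $r<\frac14$ set $G(\theta,r)=W(1,0)\delta_r(a)W(0,-1)$, so that $G(0,r)=F(r)$. The operator $T(g|_0+x)$ commutes weakly with $\delta_r(a)$. Hence, between vectors of $\mathcal E$,
$$\partial_\theta G=ir\partial_rG+\tilde\kappa(\theta)G.$$
After removing the scalar $\tilde\kappa$ by an integrating factor, this is the Cauchy–Riemann equation in $\log r+i\theta$. Thus $F$ continues holomorphically to the universal cover of $\{0<|r|<\frac14\}$. Its norm is at most $C\|a\|$ on bounded ranges of $\theta$.

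**Step 2: Periodicity.** Let $b,b'\in\mathcal A(O_2)'$, with $a,b,b'$ contractions. For $0<z\le1$ and $\operatorname{Im}t,\operatorname{Im}t'\ge0$, put
$$\Psi(z,t,t')=\langle b'\Omega,e^{it'H}\delta_{z^{n_0}}(a)e^{itH}b\Omega\rangle .$$
For $t,t'\in(-1,1)$, the operator $c=\alpha_{te_0}(b^*)\alpha_{-t'e_0}(b')$ lies in $\mathcal A(O_1)'$, and (F1) gives
$$\Psi=\sum_dz^{n_0d}\langle\Delta_{\rm mod}^{-1/4}c\Omega,\xi_d(a)\rangle .\tag{3.1}$$
This function is holomorphic and bounded by $1$ for $|z|<1$.

Let $c_n(t,t')$ be the Chebyshev coefficients of $\Psi$ on $z\in[0,\frac12]$. They are holomorphic in $t,t'$ and bounded by $2$. By Bernstein's estimate, $|c_n|\le2q^n$ for $t,t'\in(-1,1)$, with a fixed $q<1$. The two-constants theorem, applied in each variable, gives
$$|c_n(t,t')|\le2q^{n\mu(t)\mu(t')},$$
where $\mu$ is the harmonic measure of $(-1,1)$. So $\Psi$ is holomorphic near $z=0$, locally uniformly where $\mu(t)\mu(t')>0$.

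Take $t=t'=i$. The vectors $b\Omega$ are dense, so the continuation in Step 1 is single-valued in $z=r^{1/n_0}$. Being bounded, it has an expansion
$$F(r)=\sum_dr^dF_d(a),\qquad\|F_d(a)\|\le C5^d\|a\|.\tag{3.2}$$
The Taylor coefficients of $\Psi$ at $z=0$ are holomorphic in $t,t'$, with boundary values given by (3.1). Hence $\xi_d(a)=0$ implies $F_d(a)=0$. Conversely, $F_d(a)\Omega=0$ implies $\xi_d(a)=0$. To see this, take $b=1$ and note that, by (F1), the space $\Delta_{\rm mod}^{-1/4}\mathcal A(O_2)'\Omega=2^{-L_0}\Delta_{\rm mod}^{-1/4}\mathcal A(O_1)'\Omega$ is dense.

**Step 3: The fields.** By density and Assumption 2.1, finitely many of the vectors $\xi_d(a)$ can be prescribed freely. On vectors of bounded energy, define $\Phi$ by
$$e^{-H}\Phi(\xi_d(a))e^{-H}=F_d(a).$$
Homogeneity follows from uniqueness of the expansion. Rescaling (3.2) shows that the remainder in item 1 has norm at most $C(rK)^p\|a\|$ between projections $\mathbf 1(H\le K)$, for every $K>0$. A dyadic decomposition of the energy gives item 1.

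If $\xi_d(a)=v$ and the lower components of $a$ vanish, then $\Phi(v)=\lim_{r\to0}r^{-d}\delta_r(a)$. Together with (F1) and Step 2, this gives item 2.

Finally, $\xi_d(e_n)\to0$ for each $d$. By (3.2) and dominated convergence, $\|e^{-6rH}e_ne^{-6rH}\|\to0$. Hence $\|e_n\mathbf 1(H\le K)\|\to0$ for all $K$, which implies item 3. ∎

The expansion extends to unbounded operators. Let $X$ satisfy the hypotheses of Lemma 2.2 with $O=O_r$, length scale $r$, $k\geq1$ and $n=2$. Then $\xi_d(X)=\lim_K\xi_d(X_K)$ exists, has norm at most $r^dA$, and
$$\Big\|X-\sum_{d<2}\Phi(\xi_d(X))\Big\|_{4k,\ell}\le C(r/\ell)^2A,\qquad r\le\ell.\tag{3.3}$$
Indeed, apply item 1 with $p=3$ to $X_K$, where $K=\ell/r$. The terms with $2\le d<3$ are covered by the bound on $\xi_d$ in (F1), and $X-X_K$ is covered by Lemma 2.2.

Henceforth $\phi=\Phi(v)$ is a fixed Hermitian field, where $v\in\mathcal H_\Delta$ has spin zero and $0<\Delta<2$. The Hermitian ones span all fields of this dimension and spin, because $\Phi(\xi_d(a))^\dagger=\Phi(\xi_d(a^*))$.

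### 3.2 Time-ordered products

Put $|F|_{k,\ell}=\max_{|\beta|\le k}\ell^{|\beta|}\|\partial^\beta F\|_\infty$. Let $X$ be a translation covariant linear map from $C_c^\infty(\mathbb M^j)$ to forms. We call $X$ *local* if $X(F)$ is localized in $\bar O$ whenever $\operatorname{supp}F\subset\bar O^j$. We say that $X$ has *degree* $s$ if, for some $k$,
$$\|X(F)\|_{k,\ell}\le C\ell^s(1+|\log\ell|)^k|F|_{k,\ell}\quad\text{for all }\ell>0,\ F\in C_c^\infty(O_\ell^j).$$
Commutators with $H$ act as derivatives on $F$. Hence $X(F)$ is an operator on $\mathcal H^\infty$ with
$$\|N_\ell^aX(F)^\#N_\ell^{-a-2k}\|\le C_a\ell^s(1+|\log\ell|)^k|F|_{2k+a,\ell},\qquad a\in\mathbb N_0 .\tag{3.4}$$
Expanding $F$ in a Fourier series shows that products of such maps, in separate variables, are well defined and that degrees add.

**Theorem 3.2.** *There are symmetric, local, Poincaré covariant maps $T_j$ of degree $j(2-\Delta)$, with $T_1(f)=\int f(y)\alpha_y(\phi)\,d^2y$, such that the formal series*
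$$\mathsf S(g)=1+\sum_{j\ge1}\frac{i^j}{j!}T_j(g^{\otimes j}),\qquad g\in\mathcal D(\mathbb M),$$
*is unitary and causal, that is,*
$$\mathsf S(f+g+h)=\mathsf S(f+g)\mathsf S(g)^{-1}\mathsf S(g+h)\quad\text{if }\operatorname{supp}f\cap J^-(\operatorname{supp}h)=\emptyset.\tag{3.5}$$

*Proof.* We use the Epstein–Glaser induction [EG] in the form given in [BF]. Its algebraic part requires only locality and causal factorization of the lower orders. It determines $T_j$ off the total diagonal of $\mathbb M^j$, where it is locally a product of two lower orders. This map $T_j^0$ is symmetric, local and covariant, and it obeys the unitarity relation. Every symmetric extension to the diagonal satisfies (3.5) at order $j$.

**Step 1: Extension.** Choose a symmetric $\theta\in C_c^\infty(O_1^j)$, vanishing near the diagonal, such that
$$\int_0^\infty\frac{d\rho}{\rho^3}\int d^2y\ \theta\Big(\frac{x_1-y}\rho,\dots,\frac{x_j-y}\rho\Big)=1$$
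off the diagonal. It is obtained by dividing a suitable non-negative function by this integral. Write $\theta_\rho=\theta(\cdot/\rho)$ and $F_y(x)=F(x_1+y,\dots,x_j+y)$. For $|\beta|\le1$ and $d<2$, set
$$v_{\beta d}(\rho)=\xi_d\big(T_j^0(x^\beta\theta_\rho)\big),\qquad e=j(2-\Delta)+|\beta|+d-2 .$$
Then $\|v_{\beta d}(\rho)\|\le C\rho^{2+e}$, where here and below we omit powers of logarithms. Let $s_e(\rho)$ equal $1$, $\mathbf 1(\rho\le1)$ or $0$ according as $e<0$, $e=0$ or $e>0$. Define
$$T_j(F)=\int_0^\infty\frac{d\rho}{\rho^3}\int d^2y\ \alpha_y\Big[T_j^0(\theta_\rho F_y)-\sum_{\beta,d}s_e(\rho)\,\partial^\beta F_y(0)\,\Phi(v_{\beta d}(\rho))\Big].$$

Let $F\in C_c^\infty(O_\ell^j)$ with $|F|_{k,\ell}\le1$, for $k$ large. Then $y$ ranges over an area $C\ell^2$, and the first term vanishes for $\rho>C\ell$. For $\rho\le C\ell$, Taylor's formula and (3.3) give
$$\Big\|T_j^0(\theta_\rho F_y)-\sum_{\beta,d}\partial^\beta F_y(0)\Phi(v_{\beta d}(\rho))\Big\|_{k,\ell}\le C\rho^{j(2-\Delta)}(\rho/\ell)^2.\tag{3.6}$$
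The $(\beta,d)$ term has norm at most $C\rho^{2+e}\ell^{-|\beta|-d}$. It remains to be integrated over $\rho\le C\ell$ if $e>0$, over $\rho>C\ell$ if $e<0$, and between $C\ell$ and $1$ if $e=0$. Each contribution is $O(\ell^{j(2-\Delta)})$. So $T_j$ is a symmetric, local extension of the required degree.

**Step 2: Ambiguities.** Let $Z$ be the difference of two such extensions. Choose $\vartheta\in C_c^\infty(O_1^j)$ whose diagonal translates integrate to $1$ near the diagonal. For every $\rho$,
$$Z(F)=\rho^{-2}\int d^2y\ \alpha_yZ(\vartheta_\rho F_y).$$
Expand as in (3.6) and let $\rho\to0$. It follows that $Z$ is a limit of elements of the finite-dimensional span of the maps
$$F\mapsto\int\partial^\beta F_y(0)\,\alpha_y\Phi(v')\,d^2y,\qquad v'\in\mathcal H_d,\quad e\le0.$$
Hence $Z$ lies in that span. These maps scale as $\ell^{j(2-\Delta)-e}$, so the degree bound for $\ell\to\infty$ leaves only $e=0$.

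The boosts act diagonalizably on the remaining space, with real weights. Fields with $d<1$ are scalar, so the terms with $|\beta|=1$ have weights $\pm1$. Let $T_j^s$ be the boosted extension. Then $T_j^s-T_j$ is a continuous cocycle in $s$, and its components of non-zero weight are coboundaries. After removing them,
$$T_j^s(F)-T_j(F)=s\int F(y,\dots,y)\,\alpha_y\Phi(v')\,d^2y,\tag{3.7}$$
where $v'\in\mathcal H_d$ has spin zero and $d=2-j(2-\Delta)$.

**Step 3: Absence of a Lorentz anomaly.** We show that $v'=0$. The functional $\tau(X)=\langle v',\xi_d(X)\rangle$ is boost invariant. It is also translation invariant. Indeed, expanding $\delta_r\alpha_x(a)=\alpha_{rx}\delta_r(a)$ in $r$ shows that $\Phi(\xi_d(\alpha_xa-a))$ is a first derivative of the scalar field $\Phi(\xi_{d-1}(a))$. It therefore has spins $\pm1$ only.

By Proposition 3.1 there is a vector $\psi$ of bounded energy with $\langle\psi,\Phi(\cdot)\Omega\rangle=\langle v',\cdot\rangle$ on $\mathcal H_d$. By (3.3), a fixed finite linear combination which cancels the other powers of $t$ gives
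$$\tau(X)=t^{-d}\sum_ic_i\langle\psi,\delta_{2^{-i}t}(X)\Omega\rangle+O(t^{2-d}r^2A),\qquad t\to0.$$
This has two consequences. First, $\tau(\int f\,\alpha_y\Phi(v'))=\|v'\|^2\int f$. Secondly, $\tau$ applied to a product of two covariant maps is a limit, in tempered distributions, of matrix elements with $\Omega$ on the right. By the spectrum condition, its Fourier transform vanishes where the total momentum of either factor is spacelike.

Apply $\tau$ to the kernels of total order $j$ of $\mathsf S^{-1}D\mathsf S$ and of $(D\mathsf S)\mathsf S^{-1}$. We obtain tempered distributions $\mathsf r,\mathsf a$ of $j-1$ difference variables, supported in products of past and of future cones respectively. Their Fourier transforms are boundary values from opposite tubes. Since $\mathsf r-\mathsf a$ consists of products, they agree where all $p_1,\dots,p_{j-1}$ lie in the right wedge, and where all lie in the left wedge.

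Let $p$ be such a point. Its orbit $p_i^\pm\mapsto e^{\pm i\theta}p_i^\pm$ is a closed curve, which runs through $p$, $-p$ and the two tubes. By the edge-of-the-wedge theorem, $\hat{\mathsf r}$ and $\hat{\mathsf a}$ define a single holomorphic function near this curve. By (3.7), its derivative along the curve is a non-zero constant times $\|v'\|^2$. Hence $v'=0$.

**Step 4: Unitarity.** Put $\mathsf S_j=i^jT_j/j!$. Replace $\mathsf S_j$ by the symmetrization of
$$\tfrac12\Big(\mathsf S_j-\mathsf S_j^\dagger-\sum_{0<m<j}\mathsf S_m^\dagger\mathsf S_{j-m}\Big).$$
This changes nothing off the diagonal, preserves the properties above, and gives unitarity at order $j$. ∎

**Remark 3.3.** By Step 2, $T_j$ is determined by the lower orders unless $2-j(2-\Delta)$ is the dimension of a scalar field. There are thus finitely many renormalization constants, which we fix once and for all.

## 4 Summation of the perturbative series

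Set $\sigma=(2-\Delta)/3$. We measure couplings at the scale $\ell$ by
$$[g]_{k,\ell}=\ell^\sigma|g|_{k,\ell},\qquad\text{so that}\qquad[g]_{k,\ell}\le M^{-\sigma}[g]_{k,M\ell}\quad\text{for }M\ge1.$$

**Definition 4.1.** A *local S-matrix* is a map $S$ from $\mathcal D(\mathbb M)$ to the unitaries on $\mathcal H$ which obeys $S(0)=1$ and (3.5). It is *asymptotic to $\mathsf S$ at order $\nu$* if there are $k$, $C$ and $\eta>0$ such that
$$\Big\|\Big(S(g)-\sum_{j<\nu}\frac{i^j}{j!}T_j(g^{\otimes j})\Big)N_\ell^{-k}\Big\|\le C[g]_{k,\ell}^\nu$$
for all sufficiently small $\ell$ and all $g$ supported in a translate of $O_\ell$ with $[g]_{k,\ell}\le\eta$.

**Theorem 4.2.** *There is exactly one local S-matrix $S$ which is asymptotic to $\mathsf S$ at some order $\nu>2/\sigma$. It is asymptotic at every order, and*
$$S(g)\in\mathcal A(O)\ \text{ for } g\in\mathcal D(O),\qquad\alpha_pS(g)=S(pg).$$
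*For $\psi\in\mathcal H^\infty$, the map $g\mapsto S(g)\psi$ is smooth with values in $\mathcal H^\infty$.*

The proof occupies this section. It rests on a decomposition into cells. Take $\varpi\in\mathcal D((-\frac34,\frac34))$ whose integer translates sum to $1$, and put
$$\chi_n=\varpi(100x^0/\ell-n),\qquad\kappa_m=\varpi(10x^1/\ell-m).$$
For a local S-matrix, (3.5) gives, with larger indices to the left,
$$S(g)=\prod_nS((\chi_n+\chi_{n+1})g)S(\chi_ng)^{-1},\qquad S(G)=\prod_mS((\kappa_m+\kappa_{m+1})G)S(\kappa_mG)^{-1}.\tag{4.1}$$
The second formula holds if $G$ is supported in a *slab*, by which we mean a horizontal strip of height $\ell/40$. This applies to all the arguments in the first formula.

For $g\in\mathcal D(O_{2M\ell})$ we thus get at most $CM$ slab factors and $CM^2$ *cell factors* $S(\zeta g)^{\pm1}$. Each cut-off $\zeta$ is supported in a translate of $O_\ell$ and obeys $|\zeta|_{k,\ell}\le C_k$. Furthermore, for $G,h$ in a slab and $\tilde\kappa_m=\kappa_{m-1}+\kappa_m+\kappa_{m+1}$,
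$$S(G)^{-1}DS(G)[h]=\sum_mS(\tilde\kappa_mG)^{-1}DS(\tilde\kappa_mG)[\kappa_mh].\tag{4.2}$$

### 4.1 A unitary regularization

Fix an integer $\nu>2/\sigma$. It is essential that the regularization be exactly covariant under time translations.

**Lemma 4.3.** *There are $k\ge2$ and, for $0<\epsilon\le1$, self-adjoint operators $w_\epsilon(g;y)\in\mathcal A(O_\epsilon+y)$ with the following properties.*

1. *They are translation covariant and depend only on $g|_{O_\epsilon+y}$.*
2. *They are polynomials in $g$ of degree at most $\nu$, without constant term. Their multilinear coefficients are bounded by $C\epsilon^{\sigma/2-2}$ with respect to $[\,\cdot\,]_{k,\epsilon}$.*
3. *Let $S_\epsilon(g)$ be the unitary time-ordered exponential of $i\int w_\epsilon(g;y)\,d^2y$. For $j\le\nu$, $\epsilon\le\ell\le2$ and $h_i\in\mathcal D(O_\ell)$ with $[h_i]_{k,\ell}\le1$,*
$$\|D^jS_\epsilon(0)[h]N_\ell^{-k}\|\le C,\qquad\big\|\big(D^jS_\epsilon(0)[h]-i^jT_j(h_1\otimes\dots\otimes h_j)\big)N_\ell^{-k}\big\|\le C\epsilon .$$

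*Proof.* Let $\varrho\in\mathcal D(O_{1/8})$ have integral $1$. Put $\varrho_y(x)=\epsilon^{-2}\varrho((x-y)/\epsilon)$ and $\vartheta_t=\int_{y^0<t}\varrho_y\,d^2y$. Differentiating $\mathsf S(\vartheta_tg)$ in $t$ shows that $\mathsf S(g)$ is, order by order, the time-ordered exponential of $i\int w(g;y)\,d^2y$, where
$$w(g;y)=-i\,D\mathsf S(\vartheta_{y^0}g)[\varrho_yg]\ \mathsf S(\vartheta_{y^0}g)^{-1}.$$

By (3.5), only the values of $\vartheta_{y^0}g$ near $J^+(\operatorname{supp}\varrho_y)$ matter. We may therefore multiply it by a cut-off supported in $O_{\epsilon/2}+y$. The coefficients $w_j$ of $w(g;0)$ are thus symmetric operators localized in $\bar O_{\epsilon/2}$. By (3.4) they obey the hypotheses of Lemma 2.2 at the scale $\epsilon$, for any given $n$, with
$$A=C\epsilon^{\sigma-2}\prod_i[g_i]_{k_n,\epsilon}.$$

On $O_{\epsilon/2}$, write $g=\sum c_m(g)e_m$, using the real Fourier series on $O_\epsilon$ of a cut-off of $g$. Then $\sum|c_m(g)|[e_m]_{k_n,\epsilon}\le C[g]_{k_n+3,\epsilon}$. For $j\le\nu$, replace each $w_j(e_{m_1},\dots,e_{m_j})$ by its truncation from Lemma 2.2 with $K=\epsilon^{-\sigma/2}$, and discard the higher orders. Translating to $y$ defines $w_\epsilon$ and gives items 1 and 2.

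For $n$ large, the truncation error is $O(\epsilon^{2\nu})$, up to a fixed power of $N_\epsilon$ on the right. Compare the two Dyson expansions by a telescoping sum, with the bounded factors on the left. There are at most $\nu-1$ other factors, each of size $O(\epsilon^{-2})$, and the integration regions are bounded. Together with (3.4), this proves item 3. ∎

We call an operator *negligible* if its norm is $O(\epsilon^n)$ for every $n$, uniformly in the data under consideration.

**Lemma 4.4.** *Fix $C_0$ and let $C_0^{-1}\epsilon^{1-\sigma/8}\le L\le C_0$. Let $f,g,h\in\mathcal D(O_L)$ have $[\,\cdot\,]_{k,\epsilon}\le C_0$, and assume that $\operatorname{supp}f$ does not meet $J^-(\operatorname{supp}h+C_0^{-1}Le_0)$. Then $S_\epsilon$ satisfies (3.5) up to a negligible error.*

*Proof.* Put $G=g+sf+s'h$ with $s,s'\in[0,1]$. By unitarity, it suffices to show that $\partial_s\big(S_\epsilon(G)^{-1}\partial_{s'}S_\epsilon(G)\big)$ is negligible. Since $\partial_s\partial_{s'}w_\epsilon(G;y)=0$, this derivative equals
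$$-\iint_{y'^0<y^0}\big[\widehat{\partial_{s'}w_\epsilon}(y),\widehat{\partial_sw_\epsilon}(y')\big]\,d^2y\,d^2y'.$$
A hat denotes conjugation with the propagator up to the time of the point. The integral runs over $y\in\operatorname{supp}h+O_\epsilon$ and $y'\in\operatorname{supp}f+O_\epsilon$.

We use the iteration of Lieb and Robinson [LR]. Fix $y'$. Let $c(y)$ be the supremum of $\|[\hat A,\hat B]\|$ over contractions $A\in\mathcal A(O_\epsilon+y)$ and $B\in\mathcal A(O_\epsilon+y')$. Write $z\preceq y$ if $z^\pm\le y^\pm+2\epsilon$. Among the points with $z^0\le y^0$, only those with $z\preceq y$ carry an interaction which can fail to commute with $A$. The Heisenberg equation and the Jacobi identity give
$$c(y)\le2\cdot\mathbf 1(y'\preceq y)+C\epsilon^{\sigma/2-2}\int c(z)\,d^2z,$$
the integral being over $z\in O_{L+\epsilon}$ with $z\preceq y$ and $y'^0\le z^0\le y^0$.

Iterate $n=\lfloor L/(4C_0\epsilon)\rfloor$ times. The inhomogeneous terms vanish by the assumption on the supports. Along a chain $z_n\preceq\dots\preceq z_1$, both sequences $z_i^\pm-2i\epsilon$ decrease within an interval of length $Cn\epsilon$. The chains therefore have volume at most $((Cn\epsilon)^n/n!)^2\le(C'\epsilon)^{2n}$. Hence $c(y)\le2(C''\epsilon^{\sigma/2})^n$, and $n\to\infty$ as $\epsilon\to0$. ∎

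Derivatives of $S_\epsilon$ of any fixed order are bounded by a power of $\epsilon^{-1}$. By the Landau–Kolmogorov inequality, the errors in Lemma 4.4 thus have negligible derivatives with respect to the test functions. In particular, (4.1), its derivatives and (4.2) hold for $S_\epsilon$ up to negligible errors. The commutators of these errors with $H$ are negligible too, if the test functions have two more bounded derivatives.

### 4.2 Estimates uniform in the regularization

Put $k'=k+\nu+1$.

**Proposition 4.5.** *There are $\eta>0$ and $1\le B_1\le\dots\le B_\nu$ such that, for all small $\epsilon$ and all $\epsilon\le\ell\le1$,*
$$\|D^jS_\epsilon(g)[h_1,\dots,h_j]N_\ell^{-j}\|\le B_j\prod_i[h_i]_{k+j,\ell},\qquad1\le j\le\nu,\tag{4.3}$$
*whenever $g,h_i\in\mathcal D(O_\ell)$ and $[g]_{k',\ell}\le\eta$.*

*Proof.* We write $S$ for $S_\epsilon$. For $\ell\le\epsilon^{1-\sigma/8}$, the integrated interaction and its derivatives are $O(\epsilon^{\sigma/4})$, so (4.3) holds. We now pass from $\ell\ge\epsilon^{1-\sigma/8}/M$ to $M\ell\le1$.

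The parameters are chosen in the order $M$, $B_1,\dots,B_\nu$, $\eta$, $\epsilon$. Constants $C$ depend on none of them. The letter $Q_j$ denotes constants which depend only on $M$ and $B_1,\dots,B_{j-1}$.

**Step 1: Energy bounds at the scale $\ell$.** Covariance gives $i[H,S(g)]=-DS(g)[\partial_0g]$. Thus a $b$-fold commutator of $D^jS(g)[h]$ with $N_\ell$ is a sum of terms $D^{j+i}S(g)$, $i\le b$. Their arguments are $\ell\partial_0$-derivatives of the $h$'s and of $i$ copies of $g$. We insert this in
$$N_\ell^aXN_\ell^{-a}=\sum_b\tbinom ab\operatorname{ad}_{N_\ell}^b(X)N_\ell^{-b}$$
and take $\eta B_\nu$ small. For $a+j\le\nu$ we obtain
$$\|N_\ell^aS(g)^{\pm1}N_\ell^{-a}\|\le1+CB_\nu[g]_{k',\ell},\tag{4.4}$$
$$\|N_\ell^aD^j(S^{\pm1})(g)[h]N_\ell^{-a-j}\|\le(CB_j+Q_j)\prod_i[h_i]_{k+j+a,\ell}.\tag{4.5}$$
For the inverse, (4.4) follows from a Neumann series, because $N_\ell^aSN_\ell^{-a}$ is close to the unitary $S$. Then (4.5) follows by differentiating $SS^{-1}=1$.

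**Step 2: Summing over cells.** Let $g\in\mathcal D(O_{M\ell})$ with $[g]_{k',M\ell}\le\eta$. For $M$ large, $[\zeta g]_{k',\ell}\le CM^{-\sigma}\eta\le\eta$ in each cell. For $\eta$ small, any product of the $CM^2$ bounds (4.4) is at most $2$. Apply Leibniz's rule to (4.1). The constant $B_j$ enters only when all derivatives fall on a single factor. Hence, for $h_i\in\mathcal D(O_{2M\ell})$,
$$\|D^jS(g)[h]N_\ell^{-j}\|\le(CM^2B_j+Q_j)\prod_i[h_i]_{k+j,\ell}.\tag{4.6}$$

**Step 3: Summing over rows.** Suppose that, for some $K\geq1$, the first derivative in each cell obeys
$$\|DS[h](K+\ell H)^{-1}\|\le B[h]_{k+1,\ell}.\tag{4.7}$$
By (4.3), this is true for $K=1$ and $B=B_1$. The summands in (4.2) are skew-adjoint, and they belong to double cones of radius $2\ell$ placed along a horizontal line. For $G,h$ in a slab, with supports of length at most $m\ell$, the rescaled Lemma 2.3 gives
$$\|DS(G)[h](mK+\ell H)^{-1}\|\le CB[h]_{k+1,\ell}.\tag{4.8}$$

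Now differentiate the first formula in (4.1). There are $CM$ terms. By Step 2, every partial product $V$ of slab factors obeys $\|N_\ell VN_\ell^{-1}\|\le3$. Therefore $\|DS(g)[h](MK+\ell H)^{-1}\|\le CMB[h]_{k+1,\ell}$, which implies
$$\|DS(g)[h](M^2K+M\ell H)^{-1}\|\le CM^{-\sigma}B\,[h]_{k+1,M\ell}.\tag{4.9}$$

**Step 4: Closing the induction.** Let $h_i\in\mathcal D(O_{M\ell})$ with $[h_i]_{k+j,M\ell}\le1$. Put $Y=D^jS(g)[h]N_{M\ell}^{-j}$. If $j=\nu$, then (4.6) gives
$$\|Y\|\le CM^{2-\nu\sigma}B_\nu+Q_\nu.$$

Let $j<\nu$ and $E=\mathbf 1(\ell H\le M)$. On the range of $1-E$ we have $N_\ell\le2N_{M\ell}/M$. Using (4.6) for $j\ge2$ and (4.9) for $j=1$, we get
$$\|Y(1-E)\|\le CM^{-\sigma}B_j+Q_j .$$

To estimate $YE$, let $\bar h_i$ be the convolution of $h_i$ with an even mollifier supported in $O_\ell$. Then $[h_i-\bar h_i]_{k+j,\ell}\le CM^{-2-\sigma}$. By (4.6), replacing all $h_i$ by $\bar h_i$ costs at most $CM^{-\sigma}B_j+Q_j$. All norms $[\bar h_i]_{m,\ell}$ are bounded, and
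$$D^jS(g)[\bar h]E=D^jS(0)[\bar h]E+\int_0^1D^{j+1}S(sg)[\bar h,g]E\,ds .$$
By Lemma 4.3, the first term is bounded by a constant depending only on $M$. By (4.6), the second has norm at most $1$ if $\eta$ is small.

For $M$ large, we conclude in all cases that $\|Y\|\le\frac12B_j+Q_j$. Choosing successively $B_j\ge2Q_j$ completes the proof. ∎

### 4.3 Removing the regularization

The last argument resembles the sewing lemma of rough path theory [Gu].

*Proof of Theorem 4.2.* For $\ell\le1$ define
$$d(\ell)=\sup_g\ [g]_{k',\ell}^{-\nu}\ \limsup_{\epsilon,\epsilon'\to0}\|(S_\epsilon(g)-S_{\epsilon'}(g))N_\ell^{-\nu}\|,$$
where $g\in\mathcal D(O_\ell)$ and $0<[g]_{k',\ell}\le\eta$.

The Taylor coefficients of order $j<\nu$ converge with the weight $N_\ell^{-k}$ by Lemma 4.3, and they are bounded with the weight $N_\ell^{-j}$ by (4.3). Hence they converge with the weight $N_\ell^{-\nu}$. Taylor's formula and (4.3) then give $d(\ell)\le2B_\nu$.

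Next, compare the two products of cell factors by telescoping. The factors on the left of the difference are unitary, and those on its right obey (4.4). For inverse factors we use $S^{-1}-S'^{-1}=S'^{-1}(S'-S)S^{-1}$. We obtain
$$d(M\ell)\le CM^{2-\nu\sigma}d(\ell)\le\tfrac12d(\ell).\tag{4.10}$$
Since $d$ is bounded, it vanishes. Thus $S_\epsilon(g)^{\pm1}$ converge strongly for these $g$. For arbitrary $g\in\mathcal D(\mathbb M)$, all cell norms $[\zeta g]_{k',\ell}$ are below $\eta$ once $\ell$ is small, so (4.1) gives convergence again.

The limit $S^{(\nu)}$ is unitary, localized and translation covariant. It is causal by Lemma 4.4. It inherits (4.4), and it is asymptotic to $\mathsf S$ at all orders up to $\nu$.

Let $S'$ be a local S-matrix which is asymptotic at an order $\nu'>2/\sigma$, with the weight $N_\ell^{-k_1}$. Take $\nu\ge\max(\nu',k_1)$. Repeat the last argument for $S'-S^{(\nu)}$, with the power $\nu'$ of a sufficiently strong test function norm. Only unitarity and (4.1) are needed for $S'$. Choosing $M$ and then $\eta$ anew, we get (4.10), so that $S'=S^{(\nu)}$. This proves uniqueness, and it shows that $S=S^{(\nu)}$ does not depend on $\nu$.

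By Theorem 3.2, $g\mapsto\alpha_p^{-1}S(pg)$ is also asymptotic to $\mathsf S$, so it equals $S$. Smoothness follows from (4.5) and (4.1), since $\nu$ is arbitrary. ∎

**Corollary 4.6.** *There are $k$ and $\eta>0$, and for every $\delta>0$ there is $K_\delta$, with the following property. Let $\ell\le\min(1,L)$. Let $g,h$ be supported in a slab and in $\{|x^1|\le L\}$, with $[g]_{k,\ell}\le\eta$. Then*
$$\|DS(g)[h]\psi\|\le[h]_{k,\ell}\,\big\|(K_\delta L/\ell+\delta\ell H)\psi\big\|,\qquad\psi\in\mathcal H^\infty .$$

*Proof.* Start from (4.7) at the scale $M^{-n}\ell$ and apply (4.9) $n$ times. This gives (4.7) at the scale $\ell$, with $B=2^{-n}B_1$ and $K=M^{2n}$. Then use (4.8) and let $\epsilon\to0$. ∎

## 5 Removing the infrared cut-off

### 5.1 Møller maps and the interacting net

We now implement the local adiabatic limit of [CDF], using relative S-matrices as in [BF, ChF]. Let $\mathfrak A$ be the C\*-algebra generated by all $\mathcal A(O)$.

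For a smooth real function $g$ with past-compact support and $h\in\mathcal D(\mathbb M)$, set
$$S_g(h)=S(g_0)^{-1}S(g_0+h),$$
where $g_0\in\mathcal D(\mathbb M)$ equals $g$ near $J^-(\operatorname{supp}h)$. By (3.5), this does not depend on $g_0$, and
$$S_g(h+h')=S_g(h)S_{g+h}(h').\tag{5.1}$$
Moreover, $S_g(h)\in\mathcal A(O)$ if $O$ contains $\operatorname{supp}h$ and $J^-(\operatorname{supp}h)\cap\operatorname{supp}g$.

**Lemma 5.1.** *Let $g_1,g_2$ have past-compact support, and let $g_1-g_2$ have future-compact support. Given $a\in\mathcal A(O)$, let $\hat O$ be a closed double cone containing $\bar O$ and $J^-(\bar O)\cap\operatorname{supp}g_2$. Choose $h\in\mathcal D(\mathbb M)$ with $g_1+h=g_2$ near $J(\hat O)$. Then the Møller map*
$$\mathscr R_{g_1,g_2}(a)\doteq S_{g_1}(h)\,a\,S_{g_1}(h)^{-1}$$
*is a well-defined automorphism of $\mathfrak A$, and*
$$\mathscr R_{g_1,g_2}\mathscr R_{g_2,g_3}=\mathscr R_{g_1,g_3},\qquad\alpha_p\mathscr R_{g_1,g_2}=\mathscr R_{pg_1,pg_2}\alpha_p .$$

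*Proof.* Two choices of $h$ differ by some $h'$ whose support is spacelike to $\hat O$. The set $J^-(\operatorname{supp}h')\cap\operatorname{supp}(g_1+h)$ meets neither $J^+(\bar O)$ nor $J^-(\bar O)$, since otherwise $\operatorname{supp}h'$ would meet $J^+(\hat O)$. So $S_{g_1+h}(h')$ is a product of S-matrices localized in the two wedges spacelike to $\bar O$. It commutes with $a$, and (5.1) gives independence of $h$.

The composition law follows from (5.1), choosing $g_1+h=g_2$ on a sufficiently large region. It implies invertibility. Covariance follows from that of $S$. ∎

Fix $\lambda\in\mathbb R$. A *switching function* is a smooth $g$ with past-compact support such that $g-\lambda$ has future-compact support. As a reference we take
$$\mathsf g=\lambda\chi(x^0/\ell),$$
where $\chi=0$ on $(-\infty,-\frac1{100}]$ and $\chi=1$ on $[-\frac1{200},\infty)$. We fix $\ell\le1$ with $|\lambda|\ell^\sigma$ so small that Corollary 4.6 applies to the couplings used below.

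**Theorem 5.2.** *The automorphisms $\beta_p=\mathscr R_{\mathsf g,p\mathsf g}\alpha_p$ form an action of the Poincaré group on $\mathfrak A$. There is an isotonous and local net of von Neumann algebras $\mathcal B(O)\subset\mathfrak A$ such that:*

1. *$\beta_p\mathcal B(O)=\mathcal B(pO)$;*
2. *each $\mathcal B(O)$ is contained in some $\mathcal A(O')$, and conversely;*
3. *$\mathcal B(O)$ contains unitaries $\mathbf S(f)$, $f\in\mathcal D(O)$, with $\beta_p\mathbf S(f)=\mathbf S(pf)$, and $\mathbf S(f)=S_{\mathsf g}(f)$ if $\operatorname{supp}f\subset\{x^0>0\}$.*

*Proof.* The group law follows from Lemma 5.1. Call $(g,O')$ *adapted* to $O$ if $g$ is a switching function equal to $\lambda$ near $J^+(\bar O)$, and $O'$ is a double cone containing $\bar O$ and $J^-(\bar O)\cap\operatorname{supp}g$. Define
$$\mathcal B_0(O)=\bigcap_{(g,O')\text{ adapted}}\mathscr R_{\mathsf g,g}(\mathcal A(O')),\qquad\mathcal B(O)=\bigvee_{\overline{O''}\subset O}\mathcal B_0(O'').$$
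Isotony, covariance and the first half of item 2 are immediate. Two double cones with spacelike closures admit adapted pairs with a common $g$ and with spacelike double cones $O'$. This gives locality.

For the second half of item 2, let $a$ be local, let $\hat O$ be as in Lemma 5.1 with $g_2=\mathsf g$, and let $\check O$ be a slightly larger closed double cone. Choose $O$ containing the compact sets
$$\check O,\qquad J^+(\check O)\cap\operatorname{supp}(\mathsf g-\lambda),\qquad J^-(\check O)\cap\operatorname{supp}\mathsf g.$$
Let $(g,O')$ be adapted to $O$. We may compute $\mathscr R_{g,\mathsf g}(a)$ with $h$ supported in $J(\check O)\cap\operatorname{supp}(\mathsf g-g)$. This set lies in $O'\cap J^-(\bar O)$, so $S_g(h)\in\mathcal A(O')$. Hence $\mathscr R_{g,\mathsf g}(a)\in\mathcal A(O')$, which means that $a\in\mathcal B_0(O)$.

Finally, put $\mathbf S(f)=\mathscr R_{\mathsf g,g}(S_g(f))$, for any switching function $g$ equal to $\lambda$ near $J^+(\operatorname{supp}f)$. If $\operatorname{supp}h$ avoids that set, (3.5) gives $S_{g+h}(f)=S_g(h)^{-1}S_g(f)S_g(h)$. So $\mathbf S(f)$ does not depend on $g$, and item 3 follows. ∎

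Item 2 is the non-linear counterpart of the equality of the massive and massless boundary images in [CDF].

### 5.2 The vacuum state

As observed in [CDF], pulling back the conformal vacuum does not in general produce an invariant state. We minimize the energy instead, following the scheme of Glimm and Jaffe [GJ]. The use of boosts is inspired by the treatment of $P(\phi)_2$ in [Gue, HO].

**Theorem 5.3.** *There is a $\beta$-invariant state on $\mathfrak A$ which is normal on every local algebra. Its GNS representation is faithful, and $\beta$ is implemented there by a strongly continuous unitary representation obeying the spectrum condition.*

*Proof.* **Step 1: Hamiltonians with a spatial cut-off.** Let $\zeta\in\mathcal D((-2,2))$ equal $1$ on $[-1,1]$, and set $g_L=\mathsf g\,\zeta(x^1/L)$. If $g-g_L$ has compact support, put
$$\mathcal V_g(t)=S_g\big(g(\cdot-te_0)-g\big)\,e^{itH}.$$
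By (5.1), this is a unitary group, and $S_{g_L}(g-g_L)$ intertwines it with $\mathcal V_{g_L}$.

Write $\phi_g(h)=-i\,\partial_sS_g(sh)|_{s=0}$. On $\mathcal H^\infty$, the generator of $\mathcal V_{g_L}$ is
$$H_L=H+V_L,\qquad V_L=-\phi_{g_L}(\partial_0g_L).$$
Only the part of $g_L$ in one slab enters $V_L$. By Corollary 4.6, for every $\delta>0$ and large $L$,
$$\|V_L\psi\|\le\delta\|H\psi\|+C_\delta L\|\psi\|.\tag{5.2}$$
Hence $H_L+uP$ is self-adjoint on $D(H)$ for $|u|<1$, and it is bounded below by $\frac12(1-|u|)H-C_uL$. Let $E(L,u)$ be the bottom of its spectrum and $E(L)=E(L,0)$. Both are $O(L)$.

**Step 2: Boosting the strip.** Let $\Lambda(x^0,x^1)=\gamma(x^0+ux^1,x^1+ux^0)$, with $\gamma=(1-u^2)^{-1/2}$, and put $L'=L/\gamma$. Let $\tau$ be smooth, with $\tau(t)=0$ for $t\le0$ and $\tau(t)=t$ for $t\ge\ell/200$. Define
$$\tilde g=\mathsf g\,\zeta\big((x^1+u\tau(x^0))/L'\big).$$
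Then $\Lambda\tilde g-g_L$ has compact support. Moreover,
$$(\partial_0-u\partial_1)\tilde g=\partial_0g_{L'}+h,$$
where $h$ is $O(1/L)$ with all its derivatives and is supported in $-\ell/100\le x^0\le\ell/200$. Also, $\tilde g=g_{L'}$ near the past of $\operatorname{supp}\partial_0g_{L'}$.

Put $\mathcal W=S_{g_L}(\Lambda\tilde g-g_L)U(\Lambda)$. Step 1, covariance of $S$ and Corollary 4.6 give
$$\mathcal W^*H_L\mathcal W=\gamma\,(H_{L'}+uP+Z),\qquad\pm Z\le C(1+H/L),\tag{5.3}$$
where $Z=-\phi_{\tilde g}(h)$. Vectors of nearly minimal energy have $\langle H\rangle=O(L)$. Hence, locally uniformly in $u$,
$$E(L,u)=\gamma^{-1}E(\gamma L)+O(1).$$

Since $2E(L)\ge E(L,u)+E(L,-u)$, the bounded function $e(L)=E(L)/L$ obeys $e(\gamma L)\le e(L)+C/L$ for $1\le\gamma\le2$. Iterating, $e(L_1)\le e(L)+2C/L$ for all $L_1\ge L$. So $e(L)$ has a limit $e_\infty$, and
$$E(L,u)=e_\infty L+o(L)\qquad\text{for all }|u|<1.\tag{5.4}$$

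**Step 3: Limits of minimizing sequences.** Call a sequence of unit vectors $\psi_n\in D(H)$ *minimizing* for $L_n\to\infty$ if
$$\langle\psi_n,H_{L_n}\psi_n\rangle=e_\infty L_n+o(L_n).$$
Its *limit state* is the weak\* limit, along a fixed free ultrafilter, of
$$\frac4{L_n}\int_{|s|\le L_n/8}\langle\psi_n,\alpha_{(0,s)}(\cdot)\psi_n\rangle\,ds .$$
Note that $\beta_{(0,s)}=\alpha_{(0,s)}$. Fix a local $a$. For large $L$ and $|t|,|s|\le L/8$, Lemma 5.1 gives
$$e^{itH_L}\alpha_{(0,s)}(a)e^{-itH_L}=\beta_{(t,s)}(a),\tag{5.5}$$
because $g_L=\mathsf g$ on the regions involved.

Let $\mathfrak A_1$ be the \*-algebra of local $a$ for which $t\mapsto\beta_{te_0}(a)$ is $C^1$ in norm, and let $\partial a$ be the derivative at $0$. We claim that every limit state $\omega$ has the following properties, with constants $C_R$ independent of the sequence:

- (a) it is invariant under spatial translations;
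- (b) $|\omega(X)|\le C_R\|XN_1^{-1}\|$ for all self-adjoint $X\in\mathcal A(O_R)$;
- (c) $\omega(\partial a)=0$ and $-i\omega(a^*\partial a)\ge0$ for all $a\in\mathfrak A_1$.

Property (a) is clear. Property (b) follows from Lemma 2.3, since $\langle\psi_n,H\psi_n\rangle\le CL_n$ for large $n$ by (5.2).

For (c), let $K_1,K_2\in\mathfrak A_1$ obey $\sum K_i^*K_i=1$, and put $X=-i\sum K_i^*\partial K_i$. Choose equally spaced points $s_m\in[-L_n/8,L_n/8]$, so far apart that distinct translates of the $K_i$ and $\partial K_i$ are spacelike separated. With $K_{\mathbf i}=\prod_m\alpha_{(0,s_m)}(K_{i_m})$, equation (5.5) gives
$$E(L_n)\le\sum_{\mathbf i}K_{\mathbf i}^*H_{L_n}K_{\mathbf i}=H_{L_n}+\sum_m\alpha_{(0,s_m)}(X).$$
Take the expectation in $\psi_n$ and average over the position of the lattice. This yields $\omega(X)\ge0$.

Choosing $K_1=e^{isa}$ and $K_2=0$, for $a=a^*$ and $s\to0^\pm$, gives $\omega(\partial a)=0$. Choosing $K_1=sa$ and $K_2=(1-s^2a^*a)^{1/2}$ gives the second part of (c), at order $s^2$.

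**Step 4: Boosted limit states.** Choose $\psi_n$ in the spectral subspace of $H_{L_n}$ for $[E(L_n),E(L_n)+L_n^{-2}]$, and let $\omega$ be its limit state. Fix a boost $\Lambda$ and put $\psi_n'=\mathcal W^*\psi_n$. By (5.3),
$$\langle\psi_n',(H_{L_n'}+uP)\psi_n'\rangle=e_\infty L_n'+o(L_n).$$
Compare this with (5.4) at two velocities on either side of $u$. We get $\langle\psi_n',P\psi_n'\rangle=o(L_n)$. Therefore $\psi_n'$ is minimizing for $L_n'$.

Its limit state is $\omega\circ\beta_\Lambda$. To see this, fix a local $a$, let $|s|\le L'/8$, and set $b=\alpha_\Lambda\alpha_{(0,s)}(a)$. For the coupling $\Lambda\mathsf g$, the double cone $\hat O$ which Lemma 5.1 associates with $b$ has bounded size and lies near $\gamma s(u,1)$.

The functions $\Lambda\tilde g-g_L$ and $\Lambda\mathsf g-\mathsf g$ are supported within bounded distance of the region between the lines $x^0=0$ and $x^0=ux^1$. There $J(\hat O)$ lies in $|x^1|\le L/4+C$. We may thus cut off both functions to the same $h$, supported in $|x^1|\le2L/5$. Since $g_L=\mathsf g$ near $J^-(\operatorname{supp}h)$, we obtain, for large $L$,
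$$\mathcal W\alpha_{(0,s)}(a)\mathcal W^*=\mathscr R_{\mathsf g,\Lambda\mathsf g}(b)=\beta_{(u\gamma s,\gamma s)}\beta_\Lambda(a).$$
By (5.5) and the choice of $\psi_n$, the time translation changes the expectation value by $O(1/L)$. Averaging over $s$ proves the assertion.

**Step 5: Conclusion.** The states obeying (a)–(c) form a weak\* compact convex set. By Step 4, it contains $\omega\circ\beta_\Lambda$ for every boost. An invariant mean over the rapidity therefore gives a boost invariant state $\bar\omega$ in this set.

By (b) and item 3 of Proposition 3.1, $\bar\omega$ is normal on each $\mathcal A(O)$. These algebras are factors, so the GNS representation is faithful.

For local $a$, the map $p\mapsto\beta_p(a)$ is strongly continuous by Theorem 4.2, and it stays locally in a fixed local algebra. In particular, $a$ is a bounded strong limit of its time averages, which belong to $\mathfrak A_1$. Hence (a) and (c) imply translation invariance, and the implementing representation of the Poincaré group is strongly continuous.

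The vectors created from the vacuum by $\mathfrak A_1$ form a core for the Hamiltonian, which is thus positive by (c). Lorentz invariance then places the energy-momentum spectrum in the closed forward cone. ∎
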